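\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,titlesec,indentfirst}
\usepackage{hyperref}
\titleformat{\section}[block]{\Large\bfseries\filcenter}{\thesection}{1em}{}
\setenumerate{label={\rm(\roman*)},itemsep=0em}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathscr M}
\newcommand{\Ha}{\mathscr H^1}
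\newcommand{\V}{\mathscr V}
\newcommand{\En}{\mathcal E}
\newcommand{\Sub}{\mathcal S}
\newcommand{\m}{\mathsf m}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{\LARGE\textbf{Compensated compactness and vortex sheets:\\ existence without a sign condition}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the planar incompressible Euler equations under the two bounds available for vortex sheets: on the energy and on the total variation of the vorticity. We prove that every datum with these bounds has a global weak solution whose energy is non-increasing and whose vorticity stays bounded in the space $\M$ of measures. This removes the sign condition from Delort's existence theorem. We also determine the weak closure of the set of such solutions and find that it retains no trace of the nonlinearity. In particular, the concentration-cancellation property of DiPerna and Majda fails for time-dependent weak solutions, even when the vorticities converge weakly-$*$ in the Hardy space $\Ha$. In every dimension, the same argument gives a global weak solution with non-increasing energy for every datum in $L^2$.
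\end{abstract}

\tableofcontents

\section{Introduction}

Existence proofs for nonlinear equations usually end with a passage to the limit. A priori bounds produce a weakly convergent sequence $(v_j)_j$, and one has to identify the limit of a nonlinear expression $F(v_j)$. Compensated compactness \cite{Tartar,CLMS} does this for special $F$, such as the div-curl product, provided a linear differential expression $\mathcal Av_j$ is under control. Guerra, Rai\c t\u a and Schrecker \cite{GRS} determined how much control is needed for $F(v_j)$ to converge in the space $\M$ of measures, in $L^1$, or in the Hardy space $\Ha$. Their results also show where the method stops. If $\mathcal Av_j$ is compact only in $W^{-1,r}$ with $r<2$, the div-curl lemma survives when the products are equi-integrable, but in general it is destroyed by concentrating fields such as
\begin{equation}\label{eq:conc}
v_j=j\,\one_{(0,1/j)^2}\,\xi,\qquad \xi\in\mathbb S^1.
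\end{equation}

The best known problem lying at this borderline is that of vortex sheets for the Euler equations
\begin{equation}\label{eq:euler}
\partial_tu+\div(u\otimes u)+\nabla p=0,\qquad \div u=0
\end{equation}
in the plane. The datum has locally finite energy and its vorticity is a finite measure. Smooth approximations then have $u_j$ bounded in $L^2_{\rm loc}$ and $\curl u_j$ bounded in $\M$, which are exactly the bounds satisfied by \eqref{eq:conc}. DiPerna and Majda \cite{DM87,DM88} asked whether the limit solves \eqref{eq:euler} in spite of possible concentrations. They called this phenomenon \textbf{concentration-cancellation} and proved it for steady flows. Delort \cite{Delort} proved it for time-dependent flows whose vorticity has a sign, and so obtained global solutions for such data. Evans and M\"uller \cite{EM} explained his result as a compensation effect: when the vorticity has a sign, the trace-free part of $u\otimes u$ lies in $\Ha_{\rm loc}$. The theorem extends to perturbations by integrable vorticities \cite{VW,Schochet} and to mirror-symmetric sheets with one sign on each side of the axis \cite{LNX}; see \cite[Chapters 10--12]{MB} for an account. To state matters precisely we need some notation.

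We work in either of the following settings, where $L^2_{\div}$ is the space of divergence-free fields in $L^2(X,\R^n)$:
\begin{enumerate}[label={\rm(\Roman*)}]
\item $X=\T^n$ or $X=\R^n$ with $n\ge2$, $b=0$ and $H=L^2_{\div}$;
\item $X=\R^2$, $b$ is the Biot--Savart velocity of a radial function in $C_c^\infty(\R^2)$, and $H=L^2_{\div}\cap L^{4/3}$.
\end{enumerate}
Setting (II) accommodates sheets with non-zero total circulation, which have infinite energy. There $b$ is a smooth steady solution with $b=O(|x|^{-1})$ and $\nabla b=O(|x|^{-2})$, so $b\in L^4$. For $u\in b+H$ we define the flux and the \textbf{energy} by
$$Q(u)\equiv u\otimes u-b\otimes b\in L^1,\qquad \En(u)\equiv\int_X\big(|u|^2-|b|^2\big)\dif x .$$
If $n=2$, we let $\m(u)\in[0,\infty]$ be the total variation of $\curl u$. If $n\geq3$ we set $\m(u)\equiv\infty$, so that the statements about vorticity below are void. A \textbf{datum} is a field $u_0\in b+H$, with $\m(u_0)<\infty$ in setting (II). A \textbf{weak solution} on an interval $I$ is a weakly continuous map $u\colon I\to b+H$ such that
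$$\langle u(t)-u(s),\varphi\rangle=\int_s^t\!\!\int_X\nabla\varphi:u\otimes u\dif x\dif t'\qquad\text{for all }s,t\in I,\ \varphi\in\V,$$
where $\V$ is the space of divergence-free fields in $C_c^\infty(X,\R^n)$. Since $b$ is steady, $u\otimes u$ may be replaced by $Q(u)$.

The compactness principle behind Delort's theorem reads as follows.

\begin{thm}[\cite{Delort,VW,Schochet}]\label{thm:delort}
Let $n=2$ and let $u_j$ be weak solutions on $(0,T)$ with
\begin{equation}\label{eq:bounds}
\sup_{j,t}\big(\|u_j(t)-b\|_H+\m(u_j(t))\big)<\infty,\qquad u_j(t)\weakto u(t)\quad\text{for all }t\in(0,T).
\end{equation}
If the negative parts of $\curl u_j(t)$ lie in a fixed weakly compact subset of $L^1$, then $u$ is a weak solution.
\end{thm}

For vorticities of arbitrary sign this leaves two questions. Does every datum with $\m(u_0)<\infty$ have a weak solution whose vorticity remains a measure? Is \eqref{eq:bounds} alone enough to pass to the limit? We show that the answer to the first is yes, and to the second no.

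\subsection{Existence for arbitrary data}

\begin{bigthm}\label{thm:A}
Let $u_0$ be a datum and let $\eps>0$. There is a weak solution $u$ on $[0,\infty)$ with $u(0)=u_0$ such that
\begin{enumerate}
\item $\En(u(t))\le\En(u(s))$ whenever $0\le s\le t$;
\item $\m(u(t))\le\m(u_0)+\eps$ for all $t\ge0$.
\end{enumerate}
Moreover, $\|u(t)-u(s)\|_{L^2}\to0$ as $t\downarrow s$, for every $s\geq0$.
\end{bigthm}

In the classical formulation of the vortex sheet problem, this gives:

\begin{bigcor}\label{cor:B}
Let $\omega_0\in H^{-1}(\R^2)$ be a compactly supported signed measure with Biot--Savart velocity $u_0$, and let $\eps>0$. Then \eqref{eq:euler} has a distributional solution $u\in L^\infty_{\rm loc}([0,\infty),L^2_{\rm loc}(\R^2))$ with
$$\lim_{t\downarrow0}\|u(t)-u_0\|_{L^2}=0,\qquad \sup_{t\geq 0}\|\curl u(t)\|_{\M}\le\|\omega_0\|_{\M}+\eps .$$
\end{bigcor}

The proof uses convex integration, introduced for \eqref{eq:euler} by De Lellis and Sz\'ekelyhidi \cite{DS09,DS10}. With that method Wiedemann \cite{Wiedemann} obtained weak solutions for all periodic $L^2$ data, but with an upward jump of the energy at $t=0$. Solutions obeying the energy inequality were found for a dense set of data by Sz\'ekelyhidi and Wiedemann \cite{SW}, for the flat sheet by Sz\'ekelyhidi \cite{Sz}, and for sufficiently regular sheets of any sign by Mengual and Sz\'ekelyhidi \cite{MS}. None of these constructions controls the vorticity. Bru\`e, Colombo and Kumar \cite{BCK} were the first to reach integrable vorticity by convex integration, for a dense set of data on $\T^2$. To our knowledge, part (i) of Theorem \ref{thm:A} is new even without part (ii), in every dimension.

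Theorem \ref{thm:A} rests on the following alternative, which shows in particular that every datum has an energy-conserving solution for a short time.

\begin{bigthm}\label{thm:C}
For every datum $u_0$, at least one of the following holds.
\begin{enumerate}
\item For some $T>0$ there is exactly one weak solution on $[0,T]$ with $u(0)=u_0$, $\En(u(t))\le\En(u_0)$ and $\m(u(t))\le\m(u_0)$. It is $L^2$-continuous and conserves energy.
\item For every $\eps>0$ there are $T>0$ and infinitely many weak solutions on $[0,T]$ with $u(0)=u_0$ and $\m(u(t))\le\m(u_0)+\eps$. They are $L^2$-continuous, conserve energy, and are pairwise distinct at every positive time.
\end{enumerate}
\end{bigthm}

\subsection{Weak topologies for the vorticity: $\M$, $L^1$ and $\Ha$}

Our last main theorem describes all limits of sequences satisfying \eqref{eq:bounds}. The only thing they inherit from the equation is a modulus of continuity in time. We write $\nabla^s$ for the symmetric gradient.

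\begin{bigthm}\label{thm:D}
Let $n=2$ and let $u\colon[0,T]\to b+H$ be weakly continuous with $\sup_t\m(u(t))<\infty$. The following are equivalent:
\begin{enumerate}
\item there are weak solutions $u_j$ on $(0,T)$ satisfying \eqref{eq:bounds};
\item there is $C$ such that $|\langle u(t)-u(s),\varphi\rangle|\le C|t-s|\,\|\nabla^s\varphi\|_{L^\infty}$ for all $s,t$ and all $\varphi\in\V$.
\end{enumerate}
The $u_j$ can be taken $L^2$-continuous, with energy independent of $t$ and $j$. If $u$ is independent of time, or if $X=\T^2$ and $u$ is smooth with constant mean, then {\rm(ii)} holds and one can also arrange that
\begin{equation}\label{eq:Dhardy}
\sup_{j,t}\|\curl(u_j-u)(t)\|_{\Ha}<\infty .
\end{equation}
\end{bigthm}

Thus, of the three topologies compared in \cite{GRS}, weak compactness of the vorticity in $L^1$ allows one to pass to the limit in \eqref{eq:euler}, while weak-$*$ compactness in $\M$ or in $\Ha$ does not. Example \ref{ex:flat} shows that concentration-cancellation fails even along energy-conserving solutions which all start from the same pair of flat sheets.

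\begin{rmk}
These results concern weak solutions. We do not claim that the solutions in Theorem \ref{thm:C}(ii) are limits of smooth or viscous flows, and we do not decide whether such limits always solve \eqref{eq:euler}. Our method also does not give $\eps=0$ in Theorem \ref{thm:A}.
\end{rmk}

The proofs have two ingredients. The first is to set \eqref{eq:conc} in motion. A small, fast vortex can supply a prescribed stress on time average, at a cost in vorticity that does not depend on its size. This idea, and the time corrector that goes with it, come from \cite{BCK}, where the vortex is a Lamb--Chaplygin dipole. We use instead a slender slug of fluid moving at its own velocity. It solves the equations only up to a relative error $\eps$, but it wastes only a fraction $\eps$ of its energy, and its vorticity grows only polynomially in $1/\eps$.

The second ingredient produces the spare energy needed to pay for this waste. If some relaxed solution develops an energy defect at arbitrarily small times, we discard the defect by restarting the flow, a device familiar from the selection of dissipative solutions \cite{BFH}. We then average the restarted flows with slowly decaying weights. The result has spare energy at least a power of its defect, with exponent close to one, and this is enough to keep the vorticity of the slugs bounded.

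The paper is arranged as follows. In \S\ref{sec:prelim} we collect facts about stresses and subsolutions. The moving slugs are constructed in \S\ref{sec:block}, and in \S\ref{sec:iteration} we use them to turn subsolutions into solutions. Theorems \ref{thm:A} and \ref{thm:C} and Corollary \ref{cor:B} are proved in \S\ref{sec:existence}, and Theorem \ref{thm:D} in \S\ref{sec:closure}.

\section{Function spaces and subsolutions}\label{sec:prelim}

\subsection{Notation}

We write $\|\cdot\|_p$ for the norm of $L^p(X)$ and $\PP$ for the Leray projection, which is bounded on $L^p$ for $1<p<\infty$. We fix a radial probability density $\phi\in C_c^\infty(B_1)$ and write $\phi_r\equiv r^{-n}\phi(\cdot/r)$, and similarly for other kernels. On $\T^n$, compactly supported functions on $\R^n$ are identified with their periodisations.

The space $H$ is reflexive and separable. No non-zero element of $H$ annihilates $\V$, so $\V$ is dense in $H^*$. Each $u\in b+H$ defines an element of $H^*$.

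The Hardy space is used only for $n=2$. We need only that it is a Banach space embedded in $L^1$, and that
\begin{equation}\label{eq:atom}
\|g\|_{\Ha}\le C|B|\,\|g\|_\infty
\end{equation}
if $g$ has mean zero and is supported in a ball $B$, or in $B=\T^2$; see \cite[Chapter III]{Stein}.

\subsection{Stresses}

From now on $\M$ denotes the finite Radon measures on $X$ with values in the symmetric matrices, with total variation norm $\|\cdot\|$. We set $\Tr U\equiv(\operatorname{tr}U)(X)$, so that $\En(u)=\Tr Q(u)$, and $\|U\|\le\Tr U$ if $U\ge0$.

For $U\in\M$, the symbol $\PP\div U$ denotes the functional $\varphi\mapsto-\int\nabla\varphi:\mathrm dU$ on $\V$. We write $U\sim U'$ if $\PP\div U=\PP\div U'$. Measures of the form $\mu\,\Id$, with $\mu$ scalar, are equivalent to zero. Hence the Lipschitz map $U\mapsto U^+\equiv U+|U|\,\Id$ satisfies
\begin{equation}\label{eq:plus}
U^+\sim U,\qquad U^+\ge0,\qquad \Tr U^+\le2n\|U\| .
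\end{equation}
Finally, $\M_0$ is the linear space of those $U\in\M$ which are equivalent to an $L^1$ function.

\begin{lemma}\label{lem:antidiv}
Let $g\in C_c^\infty(\R^n)$ be even with mean zero. For $\xi\in\R^n$ there is a symmetric field $K\in C_c^\infty(\R^n)$, linear in $\xi$, with $\div K=g\,\xi$.
\end{lemma}

\begin{proof}
The moments of $g$ of order at most one vanish, so $g=\div\div k$ for a symmetric $k\in C_c^\infty$. Take $K=\xi\otimes\div k+\div k\otimes\xi-(\xi\cdot\nabla)k$.
\end{proof}

Let $J^\xi$ be this field for $g=\div(x\phi)$. Since $\partial_s\phi_s=-s^{-1}g_s$, we have
\begin{equation}\label{eq:J}
(\phi_r-\phi_\rho)\,\xi=\div\int_r^\rho J^\xi_s\dif s,\qquad 0<r<\rho .
\end{equation}

\begin{lemma}\label{lem:M0}
If $U\in\M$ and $\PP\div U=z$ for some $z\in L^2_{\div}$, then $U\in\M_0$.
\end{lemma}

\begin{proof}
We may assume $U\ne0$. By density, the identity $\langle z,\psi\rangle=-\int\nabla\psi:\mathrm dU$ holds for all divergence-free $\psi\in\bigcap_kW^{k,2}$. Choose $\zeta\in C_c^\infty(X,[0,1])$ with $\int(1-\zeta)\dif|U|\le\|U\|/8$; on the torus take $\zeta=1$.

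Let $\varphi\in\V$ with $\|\nabla^s\varphi\|_\infty\le1$, let $0<\ell<1$ and put $\psi=\varphi-\varphi*\phi_\ell$. Letting $r\to0$ in \eqref{eq:J} and using the symmetry of $J^\xi$, we find
$$\xi\cdot\psi=\sum_{i,j}\int_0^\ell(J^\xi_s)_{ij}*(\nabla^s\varphi)_{ij}\dif s,\qquad\text{so}\qquad\|\psi\|_{C^{0,1/2}}\le C\int_0^\ell s^{-1/2}\dif s\le C\ell^{1/2}.$$
Write $\PP(\zeta\psi)=\zeta\psi-\nabla q$, where $\Delta q=\nabla\zeta\cdot\psi$. Schauder's estimate gives $\|\nabla^2q\|_\infty\le C_\zeta\ell^{1/2}$. Now
$$\int\nabla\psi:\mathrm dU=-\langle z,\zeta\psi\rangle+\int\big[(1-\zeta)\nabla^s\psi-\psi\otimes\nabla\zeta+\nabla^2q\big]:\mathrm dU .$$
As $|\nabla^s\psi|\le2$, the right-hand side has modulus at most $\|U\|/2$ once $\ell=\ell_0$ is small, uniformly in $\varphi$. The left-hand side equals $\int\nabla^s\varphi:\mathrm d(U-U*\phi_{\ell_0})$. By the Hahn--Banach and Riesz theorems, $U-U*\phi_{\ell_0}\sim U_1$ for some $U_1\in\M$ with $\|U_1\|\le\|U\|/2$.

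Since $\PP\div U_1=z-z*\phi_{\ell_0}\in L^2_{\div}$, we can repeat the argument. With $U_0=U$ we obtain $U\sim\sum_{j\geq0}U_j*\phi_{\ell_j}$, and the series converges in $L^1$.
\end{proof}

\subsection{Subsolutions}

\begin{defn}
A \textbf{subsolution} on an interval $I$ is a pair $(u,R)$, where $u\colon I\to b+H$ is weakly continuous, $R\colon I\to\M$ is weakly-$*$ measurable and locally bounded, $R(t)\ge0$, and
$$\partial_tu+\PP\div\big(Q(u)+R\big)=0$$
when tested against $\V$ and integrated in time. Its \textbf{total energy} is $\En(u)+\Tr R$. A subsolution on an open interval is \textbf{regular} if $u-b$ and $R$ are norm continuous, with values in $H$ and $\M_0$ respectively.
\end{defn}

For $u,v\in b+H$ and $w=v-u$ we have
\begin{equation}\label{eq:expand}
Q(v)=Q(u)+u\otimes w+w\otimes u+w\otimes w,\qquad \En(v)=\En(u)+2\langle u,w\rangle+\|w\|_2^2 .
\end{equation}
So $\En$, like $\m$, is convex and weakly lower semicontinuous. It also follows that uniformly bounded subsolutions $(u^j,R^j)$ can be averaged. If $c_j\ge0$ and $\sum c_j=1$, then
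\begin{equation}\label{eq:convex}
u=\sum_jc_ju^j,\qquad R=\sum_jc_j\big(R^j+(u^j-u)\otimes(u^j-u)\big)
\end{equation}
satisfy $Q(u)+R=\sum c_j(Q(u^j)+R^j)$. Hence $(u,R)$ is a subsolution, and its total energy is the average of the total energies.

\begin{lemma}\label{lem:apriori}
Let $(u,R)$ be a subsolution on $[0,T]$. Suppose that $T$, $\|u(0)-b\|_H$ and the total energy are at most $\Lambda$, and in setting {\rm(II)} that $\m(u(t))\le\Lambda$. Then $\|u-b\|_H+\|R\|\le C_\Lambda$ almost everywhere. Consequently
\begin{equation}\label{eq:lip}
|\langle u(t)-u(s),\varphi\rangle|\le C_\Lambda|t-s|\,\|\nabla^s\varphi\|_\infty\qquad\text{for }\varphi\in\V .
\end{equation}
\end{lemma}

\begin{proof}
Only setting (II) needs an argument. Let $\tilde u=u-b$ and $y=\langle b,\tilde u\rangle$. Radial cut-offs of $b$ belong to $\V$ and converge to $b$ in $L^4$, with uniformly convergent gradients. So we may test the equation with $b$. Since $(b\cdot\nabla)b$ and $\nabla|b|^2$ are gradients in $L^2$, the mixed terms vanish and
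\begin{equation}\label{eq:y}
y'=\int\nabla b:\mathrm d(\tilde u\otimes\tilde u+R).
\end{equation}
Thus $|y'|\le C(\|\tilde u\|_2^2+\Tr R)\le C(\Lambda-2y)$, and Gronwall's inequality bounds $\|\tilde u\|_2^2+\Tr R$.

It follows that $Q(u)+R$ is bounded in $\M+L^{4/3}$. Hence $\partial_t(\tilde u*\phi)=-\PP\div((Q(u)+R)*\phi)$ is bounded in $L^{4/3}$, and so is $\tilde u*\phi$. Finally, $\tilde u-\tilde u*\phi=(k-k*\phi)*\curl\tilde u$, where $k$ is the Biot--Savart kernel. As $\phi$ is radial, $k-k*\phi$ has compact support and belongs to $L^{4/3}$. The bound on $\m(u)$ completes the proof.
\end{proof}

For a datum $u_0$, let $\Sub(u_0)$ be the set of subsolutions on $[0,1]$ such that
$$u(0)=u_0,\qquad\En(u)+\Tr R\le\En(u_0)\ \text{ a.e.},\qquad\m(u(t))\le\m(u_0)\ \text{ for all }t.$$
By lower semicontinuity, its elements satisfy $\En(u(t))\le\En(u_0)$ for every $t$. They are uniformly bounded by Lemma \ref{lem:apriori}, and $\Sub(u_0)$ is closed under the averaging \eqref{eq:convex}.

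\begin{lemma}\label{lem:S}
Let $u_0$ be a datum.
\begin{enumerate}
\item Given a sequence $(u_k,R_k)$ in $\Sub(u_0)$, there are a subsequence and $(u,R)\in\Sub(u_0)$ such that $u_k(t_k)\weakto u(t)$ whenever $t_k\to t$.
\item $\Sub(u_0)$ is not empty.
\item As $t\to0$, we have $\En(u(t))\to\En(u_0)$ and $\|u(t)-u_0\|_2\to0$, uniformly over $\Sub(u_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lemma \ref{lem:apriori} and the Arzel\`a--Ascoli theorem give the convergence of $u_k$. Along a further subsequence, $R_k+(u_k-u)\otimes(u_k-u)$ converges weakly-$*$ in the dual of $L^1((0,1),C_0(X))$ to some $R\ge0$. For each $t$, the product $u\otimes(u_k-u)$ tends to zero weakly in $L^1$, and it is uniformly bounded there. By \eqref{eq:expand}, $(u,R)$ is a subsolution. Moreover, for continuous $\eta\geq0$,
$$\int_0^1\eta\,\big(\En(u)+\Tr R\big)\dif t\le\liminf_{k\to\infty}\int_0^1\eta\,\big(\En(u_k)+\Tr R_k\big)\dif t .$$
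The bound on $\m$ passes to the limit as well.

(ii) Suppose first that $\m(u_0)<\infty$, so $n=2$. The data $u_0*\phi_{1/k}$ converge to $u_0$ in $b+H$. They generate global smooth solutions $u_k$ with $\tilde u_k=u_k-b\in C^1([0,1],W^{l,2})$ for every $l$, see \cite[Chapter 3]{MB}. The vorticity is transported, so $\m(u_k(t))\le\m(u_0)$. The energy is conserved. In setting (II) this is seen as follows: $\partial_tu_k=-\PP\div Q(u_k)$ is continuous in $L^{4/3}$, so $u_k$ stays in $b+H$, and we add twice \eqref{eq:y} to the identity $\frac{\mathrm d}{\mathrm dt}\|\tilde u_k\|_2^2=-2\int\nabla b:\tilde u_k\otimes\tilde u_k$. The argument for (i), applied to $(u_k,0)$, now gives an element of $\Sub(u_0)$.

If $\m(u_0)=\infty$, we are in setting (I). Let $u_k$ be Leray--Hopf solutions \cite{Leray,Hopf} of the Navier--Stokes equations with datum $u_0$ and viscosity $1/k$. They are weakly continuous and satisfy $\|u_k(t)\|_2\le\|u_0\|_2$. The same argument applies, since the extra term $k^{-1}\langle u_k,\Delta\varphi\rangle$ tends to zero uniformly.

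(iii) By \eqref{eq:expand}, the non-negative quantities $\En(u_0)-\En(u(t))$ and $\|u(t)-u_0\|_2^2$ add up to $-2\langle u_0,u(t)-u_0\rangle$. This tends to zero uniformly by Lemma \ref{lem:apriori} and the density of $\V$ in $H^*$.
\end{proof}

\subsection{Regularisation in time}

\begin{lemma}\label{lem:reg}
Let $(u,R)$ be a subsolution on $[0,T]$ and let $\delta\colon(0,T)\to(0,\infty)$ be continuous. There is a subsolution $(\bar u,\bar R)$ on $[0,T]$, regular on $(0,T)$, with $\bar u(0)=u(0)$ and the following properties. For each $t\in(0,T)$, the field $\bar u(t)$ is an average of values $u(t')$ with $t<t'<t+\delta(t)$, and
$$\En(\bar u(t))+\Tr\bar R(t)\le\delta(t)+\esssup_{(t,T)}\big(\En(u)+\Tr R\big).$$
\end{lemma}

\begin{proof}
Let $U=Q(u)+R$, which is bounded in $\M$. Summing a locally finite family of bump functions with small coefficients, we find a smooth $h>0$ on $(0,T)$ with
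$$h(t)<\min\{\delta(t),t,T-t\},\qquad |h'|\le1,\qquad 2n|h'|\sup\|U\|\le\delta .$$
Fix a probability density $\beta\in C_c^\infty(0,1)$ and put
$$\Av g(t)=\int g(t+h(t)s)\beta(s)\dif s,\qquad N(t)=h'(t)\int U(t+h(t)s)\,s\beta(s)\dif s.$$
Then $\bar u=\Av u$ satisfies $\partial_t\bar u+\PP\div(\Av U+N)=0$. Define
$$\bar R=\Av U-Q(\bar u)+N^+ .$$
As in \eqref{eq:convex}, $\Av Q(u)\ge Q(\bar u)$, so $\bar R\ge0$. The total energy is $\Tr\Av U+\Tr N^+$, which obeys the stated bound by \eqref{eq:plus}.

After the substitution $t'=t+h(t)s$, the averaging kernels depend smoothly on $t$ in $L^1(\mathrm dt')$. Hence $\bar u-b\in C^1((0,T),H)$ and $\bar R\in C((0,T),\M)$. Since $\PP\div(Q(\bar u)+\bar R)=-\partial_t\bar u$ lies in $L^2_{\div}$, Lemma \ref{lem:M0} gives $\bar R(t)\in\M_0$. Finally, $(\bar u,\bar R)$ is bounded, and $\bar u$ converges weakly to $u(0)$ and $u(T)$ at the endpoints.
\end{proof}

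\section{Moving concentrations}\label{sec:block}

In this section we produce a given non-negative stress from concentrated fields whose energy is almost exactly its trace. Here and in \S\ref{sec:iteration}, the constants $C$ depend only on $n$.

\begin{prop}\label{prop:block}
Let $S\in\M_0$ with $S\ge0$ and $\Tr S=1$, and let $0<\eps<1$. For all small $\tau>0$ there are a smooth symmetric field $\Psi$ on $\R\times X$, compactly supported in space, and a symmetric field $E\in C(\R,L^1)$, such that $W=\PP\div\Psi$ solves
\begin{equation}\label{eq:block}
\partial_tW+\PP\div(W\otimes W+E-S)=0
\end{equation}
and satisfies, for all $t$,
$$\|E\|_1\le\eps,\qquad\big|\|W\|_2^2-1\big|\le\eps,\qquad\|\curl W\|_{\Ha}\le C\eps^{-7}\quad\text{if }n=2.$$
Moreover, $\sup_t\big(\|\Psi\|_1+\|W\|_{4/3}\big)\to0$ as $\tau\to0$.
\end{prop}

\begin{proof}
It suffices to prove the first two bounds with $C\eps$ in place of $\eps$.

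\textbf{Step 1: the shape of a slug.} Let $N=\eps^{-4}$. For a unit vector $\xi$, let $P\subset\R^n$ be a box centred at the origin with one side of length $N^{1-1/n}$, parallel to $\xi$, and the other sides of length $N^{-1/n}$. Then $|P|=1$. We apply Plancherel's theorem and change variables so that $P$ becomes the unit cube. This gives
$$\|(1-\PP)(\one_P\,\xi)\|_{L^2(\R^n)}^2\le C\int_{\R^n}\frac{\eta_1^2}{\eta_1^2+N^2\eta_2^2}\prod_{i=1}^n\frac1{1+\eta_i^2}\dif\eta\le CN^{-1/2},$$
because the first factor is at most $|\eta_1|^{1/2}(N|\eta_2|)^{-1/2}$. Let $\Phi^\xi$ be the mollification of $\one_P$ at scale $\eps N^{-1/n}$. It is a smooth, even probability density with values in $[0,1]$, and
\begin{equation}\label{eq:shape}
\|(\Phi^\xi)^2-\Phi^\xi\|_{L^1(\R^n)}\le C\eps,\qquad\|(1-\PP)(\Phi^\xi\xi)\|_{L^2(\R^n)}\le C\eps .
\end{equation}
If $n=2$, it is supported in a ball of radius $C\eps^{-2}$ and $|\nabla\Phi^\xi|\le C\eps^{-3}$.

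\textbf{Step 2: the tracks.} Let $S\sim S'\in L^1$. For every $\ell>0$,
$$S\sim\tilde S\equiv S*\phi_\ell+(S'-S'*\phi_\ell)\in L^1 .$$
We fix $\ell$ so that the bracket has norm at most $\eps$. Next we approximate $S*\phi_\ell\geq0$ by a non-negative simple function and diagonalise its values. This yields finitely many unit vectors $\nu_i$ and functions $a_i\ge0$ with
$$\sum_i\int_Xa_i\dif x=1,\qquad\Big\|\tilde S-\sum_ia_i\,\nu_i\otimes\nu_i\Big\|_1\le2\eps .$$

Fix $0\le\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\chi(s-k)^2=1$, so that $\int\chi^2=1$, and let $Y(s)=\int_0^s\chi$. For $L>0$ set $\rho=\eps L$ and
$$\Sigma_{z,\xi}(x)=\xi\otimes\xi\int_\R\chi(s)^2\,\phi_\rho\big(x-z-LY(s)\xi\big)\dif s .$$
Translations are continuous in $L^1$. We can therefore fix $L$ so small that $\sum_i\int a_i(z)\Sigma_{z,\nu_i}\dif z$ is within $3\eps$ of $\tilde S$. This integral lies in the closed convex hull of the fields $\Sigma_{z,\xi}$ in $L^1$. Hence there are $p\ge2$, points $z_1,\dots,z_p$ and unit vectors $\xi_1,\dots,\xi_p$, repetitions being allowed, such that
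\begin{equation}\label{eq:Sbar}
\bar S\equiv\frac1p\sum_{k=1}^p\Sigma_{z_k,\xi_k}\qquad\text{satisfies}\qquad\|\tilde S-\bar S\|_1<4\eps .
\end{equation}
Extend $(z_k,\xi_k)$ $p$-periodically to $k\in\Z$ and define
$$\chi_k(s)=\chi(s-k),\qquad y_k(s)=z_k+LY(s-k)\xi_k .$$
The requirement that $y_k(s)\ne y_{k+1}(s)$ for $s\in[k,k+1]$ only excludes a curve of values of $z_k-z_{k+1}$. As $n\ge2$, we can meet it for all $k$ by a small change of $z_1,\dots,z_p$, keeping \eqref{eq:Sbar}. Everything chosen so far is independent of $\tau$.

\textbf{Step 3: the equation.} Put $s=t/\tau$ and define $r$ by $r^{n/2}=\tau/L$. Let
$$V=\frac\tau L\sum_k\chi_k(s)\,\Phi^{\xi_k}_r(x-y_k(s))\,\xi_k,\qquad\Theta=\sum_k\chi_k(s)^2\,\Phi^{\xi_k}_r(x-y_k(s))\,\xi_k\otimes\xi_k .$$
Define $\bar V$ and $\bar\Theta$ in the same way, with $\phi_\rho$ in place of $\Phi_r^{\xi_k}$. We apply Lemma \ref{lem:antidiv} to $\Phi^{\xi_k}-\phi$, rescale, and add \eqref{eq:J}. For small $r$ this gives symmetric fields $K_k\in C_c^\infty$ with
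$$\div K_k=(\Phi_r^{\xi_k}-\phi_\rho)\,\xi_k,\qquad\|K_k\|_1\le C\rho .$$
Since $y_k'=L\chi_k\xi_k$, differentiation gives
$$\partial_t(V-\bar V)+\div(\Theta-\bar\Theta)=\div F,\qquad F\equiv\frac1L\sum_k\chi_k'(s)K_k(x-y_k(s)),$$
and $\|F\|_1\le C\rho/L=C\eps$.

As a function of $s$, the field $\bar\Theta$ is $p$-periodic with mean $\bar S$. So $Z(s)=\int_0^s(\bar\Theta-\bar S)$ is smooth, periodic and independent of $\tau$. Set
$$\Psi=\frac\tau L\sum_k\chi_k(s)K_k(x-y_k(s))-\tau Z(s).$$
Then $\div\Psi=V-\bar V-\tau\div Z$, and so $\partial_t\div\Psi=\div(F-\Theta+\bar S)$. As $\tilde S\sim S$, equation \eqref{eq:block} holds with
$$E=(\Theta-W\otimes W)-F+(\tilde S-\bar S).$$

\textbf{Step 4: the estimates.} All bounds below are uniform in $t$. We have $\|\Psi\|_1=O(\tau)$. The field $\div\Psi-V$ is supported in a fixed compact set and is $O(\tau)$ in $C^1_x$.

At each time at most two consecutive slugs are present. By Step 2, their supports are disjoint when $r$ is small. Since $(\tau/L)^2=r^n$, the first bound in \eqref{eq:shape} gives $\|V\otimes V-\Theta\|_1\le C\eps$. The second gives $\|(1-\PP)V\|_2\le C\eps$ by scaling when $X=\R^n$. On $\T^n$ the same holds for small $r$, because Parseval's formula for each slug is a Riemann sum converging to the integral on $\R^n$. Hence $\|W-V\|_2\le C\eps$ for small $\tau$, and
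$$\|W\otimes W-\Theta\|_1\le C\eps .$$
This proves the bound on $E$ and, as $\Tr\Theta=1$, the bound on $\|W\|_2$. Also $\|V\|_{4/3}\le Cr^{n/4}$, so $\|W\|_{4/3}\to0$.

Finally, let $n=2$. Then $\curl W=\curl\div\Psi$ differs from $\curl V$ by $O(\tau)$ in $\Ha$. The curl of each slug has mean zero, is bounded by $Cr^{-2}\eps^{-3}$, and is supported in a ball of radius $Cr\eps^{-2}$. By \eqref{eq:atom}, its Hardy norm is at most $C\eps^{-7}$.
\end{proof}

\section{From subsolutions to solutions: $\Ha$ estimates}\label{sec:iteration}

Throughout this section $I$ is an open interval, inequalities hold at each $t\in I$, and bounds in $\Ha$ are asserted only for $n=2$. We first allow the stress to depend on time.

\begin{lemma}\label{lem:stage}
Let $u-b\in C(I,H)$ and $S\in C(I,\M_0)$, with $S\ge0$ and $e\equiv\Tr S>0$. Let $\eps\colon I\to(0,1)$ and $\delta\colon I\to(0,\infty)$ be continuous. There are $w\in C(I,L^2_{\div}\cap L^{4/3})$ and $E\in C(I,\M_0)$ such that
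$$\partial_tw+\PP\div\big(Q(u+w)-Q(u)+E-S\big)=0$$
and
\begin{gather*}
\|E\|\le\eps e,\qquad|\En(u+w)-\En(u)-e|\le\eps e,\\
\|w\|_2\le C\sqrt e,\qquad\|w\|_{4/3}\le\delta,\qquad\|\curl w\|_{\Ha}\le C\eps^{-7}\sqrt e .
\end{gather*}
\end{lemma}

\begin{proof}
Again it suffices to obtain $C\eps e$ in the first two bounds. By continuity, there are a locally finite family of compact intervals $I_i\subset I$, $i\in\mathbb N$, points $t_i\in I_i$, and smooth $\vartheta_i\ge0$ supported in $I_i$, with the following properties. Each time lies in at most two intervals, $\sum\vartheta_i^2=1$, and on $I_i$
$$\|S-S(t_i)\|\le\eps e,\qquad\tfrac12\le e/e(t_i)\le2,\qquad\tfrac12\le\eps/\eps(t_i)\le2 .$$
Let $W_i,\Psi_i,E_i$ be given by Proposition \ref{prop:block} for $S(t_i)/e(t_i)$ and $\eps(t_i)$, with a parameter $\tau_i$ to be chosen. Put $a_i=\sqrt{e(t_i)}\,\vartheta_i$, let $A_i$ be a primitive of $a_i$, and set $w_i(t)=a_i(t)W_i(A_i(t))$. Then
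$$\partial_tw_i+\PP\div\big(w_i\otimes w_i+a_i^2E_i(A_i)-a_i'\Psi_i(A_i)-\vartheta_i^2S(t_i)\big)=0 .$$

Write $u^i=u+\sum_{j<i}w_j$. We choose $\tau_1,\tau_2,\dots$ in turn, so small that on $I_i$
$$|a_i'|\,\|\Psi_i(A_i)\|_1+\|u^i\otimes w_i\|_1\le\eps e,\qquad\|w_i\|_{4/3}\le\delta/2 .$$
To see that the product can be made small, recall that as $\tau_i\to0$ the field $w_i$ stays bounded in $L^2$ and tends to zero in $L^{4/3}$. On the other hand $b\in L^4$, and $(u^i-b)(I_i)$ is compact in $L^2$, so it can be approximated uniformly by finitely many fields in $L^2\cap L^4$.

Let $w=\sum w_i$ and $D=\sum(u^i\otimes w_i+w_i\otimes u^i)$. Then $Q(u+w)-Q(u)=\sum w_i\otimes w_i+D$, and the required equation holds with
$$E=\sum_i\big(a_i^2E_i(A_i)-a_i'\Psi_i(A_i)\big)+\Big(S-\sum_i\vartheta_i^2S(t_i)\Big)-D .$$
Each term is continuous, takes values in $\M_0$, and has norm at most $C\eps e$. Moreover,
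$$\En(u+w)-\En(u)=\sum_ia_i^2\|W_i(A_i)\|_2^2+\Tr D,\qquad\Big|\sum_ia_i^2-e\Big|\le C\eps e,$$
which gives the energy estimate. The remaining bounds follow from $\sum a_i\le C\sqrt e$.
\end{proof}

In the next theorem $G$ is the energy to be added, and $\theta$ is the fraction of it not claimed by the stress. It is essential that $\theta$ may degenerate at the ends of $I$, and that the vorticity depends on it only polynomially.

\begin{thm}\label{thm:iteration}
Let $(u,R)$ be a regular subsolution on $I$. Let $G,\delta\colon I\to(0,\infty)$ and $\theta\colon I\to(0,\frac12]$ be continuous, and suppose that
$$\Tr R\le(1-\theta)G .$$
Then there is a weak solution $v$ on $I$ with $v-u\in C(I,L^2\cap L^{4/3})$ and
$$\En(v)=\En(u)+G,\quad\|v-u\|_2\le C\sqrt G,\quad\|v-u\|_{4/3}\le\delta,\quad\|\curl(v-u)\|_{\Ha}\le C\theta^{-7}\sqrt G .$$
\end{thm}

\begin{proof}
Put $e=(1-\theta/2)G$ and $S=R+\frac1n(e-\Tr R)\,\phi\,\Id$. Then $S\ge0$, $S\sim R$ and $\Tr S=e$. Apply Lemma \ref{lem:stage} with $\eps=\theta/(16n)$ and with $\delta/2$ in place of $\delta$. The pair $(u_1,R_1)=(u+w,E^+)$ is a regular subsolution. The energy still to be added is $G_1=\En(u)+G-\En(u_1)$, and by the lemma and \eqref{eq:plus},
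$$\tfrac14\theta G\le G_1\le\tfrac34\theta G\le\tfrac12G,\qquad\Tr R_1\le\tfrac18\theta G\le\tfrac12G_1 .$$
Thus $(u_1,R_1,G_1)$ satisfies the hypothesis with $\theta=\frac12$.

We repeat the construction with $\theta=\frac12$, using $2^{-q}\delta$ at the $q$-th step. We obtain regular subsolutions $(u_q,R_q)$ with
$$\En(u_q)+G_q=\En(u)+G,\qquad\Tr R_q\le G_q\le2^{-q}G,$$
and, for $q\ge1$,
$$\|u_{q+1}-u_q\|_2+\|\curl(u_{q+1}-u_q)\|_{\Ha}\le C2^{-q/2}\sqrt G .$$
So $u_q-u$ converges in $L^2\cap L^{4/3}$, locally uniformly in time, to a limit $v-u$ obeying the stated bounds. Since $Q(u_q)+R_q\to Q(v)$ in $\M$, locally uniformly in time, $v$ is a weak solution.
\end{proof}

\section{Theorems \ref{thm:A} and \ref{thm:C}: spare energy and continuation}\label{sec:existence}

Fix a datum $u_0$ and write $e_0=\En(u_0)$, $m_0=\m(u_0)$ and $\Sub=\Sub(u_0)$. The largest loss of energy possible by time $t\in(0,1]$ is
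$$f(t)\equiv\sup\big\{e_0-\En(u(s)):\ 0\le s\le t,\ (u,R)\in\Sub\big\}.$$
This function is bounded, non-negative and non-decreasing. By Lemma \ref{lem:S}(iii), $f(t)\to0$ as $t\to0$.

\begin{prop}\label{prop:slack}
Suppose that $f(t)>0$ for all $t\in(0,1]$. There are $c>0$ and $(\bar u,\bar R)\in\Sub$, regular on $(0,1)$, such that $G\equiv e_0-\En(\bar u)$ satisfies
$$0<G\le f,\qquad\Tr\bar R\le\big(1-cG^{1/28}\big)G\qquad\text{on }(0,1).$$
\end{prop}

\begin{proof}
\textbf{Step 1: restarting.} Let $j_0$ be the least integer with $2^{-j_0}<f(1)$. For $j\ge j_0$ set $t_j=\inf\{t:f(t)>2^{-j}\}$. There are $(u_k,R_k)\in\Sub$ and times $s_k\to s\le t_j$ with $\En(u_k(s_k))<e_0-2^{-j}$. By Lemma \ref{lem:S}(i) and lower semicontinuity, some $(u,R)\in\Sub$ satisfies
$$\En(u(s))\le e_0-2^{-j}.$$
The field $u(s)$ is a datum with $\m(u(s))\le m_0$. We follow $(u,R)$ up to time $s$ and continue with a time translate of an element of $\Sub(u(s))$, which exists by Lemma \ref{lem:S}(ii). The result is an element $(u^j,R^j)$ of $\Sub$ whose \emph{total} energy is at most $e_0-2^{-j}$ almost everywhere on $(t_j,1)$.

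\textbf{Step 2: averaging.} Let $(u,R)\in\Sub$ now be the average \eqref{eq:convex} of the $(u^j,R^j)$, $j\ge j_0$, with weights $c_j$ proportional to $2^{-j/28}$. Given $t\in(0,1)$, choose $j\geq j_0$ with $2^{-j}<f(t)\le2^{1-j}$. Then $t_j\le t$, and so
$$\esssup_{(t,1)}\big(\En(u)+\Tr R\big)\le e_0-c_j2^{-j}\le e_0-2c\,f(t)^{29/28},$$
with $c>0$ independent of $t$.

\textbf{Step 3: regularising.} As $f$ is positive and monotone, there is a continuous $\delta$ with $0<\delta\le cf^{29/28}$ on $(0,1)$. Lemma \ref{lem:reg} gives $(\bar u,\bar R)$ with
\begin{equation}\label{eq:slack}
\En(\bar u)+\Tr\bar R\le e_0-cf^{29/28}\qquad\text{on }(0,1).
\end{equation}
By convexity $\m(\bar u(t))\le m_0$. Hence $(\bar u,\bar R)$ itself belongs to $\Sub$, and $G\le f$ by the definition of $f$. Now \eqref{eq:slack} gives $G>0$ and $\Tr\bar R\le G-cG^{29/28}$.
\end{proof}

\begin{prop}\label{prop:local}
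Suppose that $f>0$ on $(0,1]$, let $\bar u$ be as in Proposition \ref{prop:slack}, and let $\eps>0$. There is $T\in(0,1)$ with the following property. For every continuous $\delta\colon(0,T)\to(0,\infty)$ there is a weak solution $v$ on $[0,T]$, $L^2$-continuous on $[0,T)$, such that $v(0)=u_0$, $v(T)=\bar u(T)$, $v-\bar u\in C((0,T),L^{4/3})$ and
$$\En(v)=e_0,\qquad\m(v)\le m_0+\eps,\qquad0<\|v-\bar u\|_{4/3}\le\delta\qquad\text{on }(0,T).$$
\end{prop}

\begin{proof}
We may assume $\delta(t)\le T-t$. Apply Theorem \ref{thm:iteration} to $(\bar u,\bar R)$ on $(0,T)$, with $G$ as above and $\theta=\min\{\frac12,cG^{1/28}\}$. The solution $v$ has energy $e_0>\En(\bar u)$, so $v(t)\ne\bar u(t)$. If $n=2$, then, since $G$ is bounded,
$$\m(v(t))\le m_0+C\theta(t)^{-7}G(t)^{1/2}\le m_0+C'G(t)^{1/4}\le m_0+C'f(T)^{1/4}.$$
Here $C'$ is independent of $T$ and $\delta$, and we choose $T$ with $C'f(T)^{1/4}\le\eps$.

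As $t\to0$, we have $\|v-\bar u\|_2\le C\sqrt f\to0$, and $\|\bar u-u_0\|_2\to0$ by Lemma \ref{lem:S}(iii). As $t\to T$, we have $\|v-\bar u\|_{4/3}\to0$. Since $v-b$ is bounded in $H$, it follows that $v$ extends to a weak solution on $[0,T]$ with the stated endpoint values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose first that $f(T)=0$ for some $T\in(0,1]$. Every $(u,R)\in\Sub$ then has $\En(u)=e_0$ on $[0,T]$, and so $R=0$ almost everywhere there. Thus $u$ is an energy-conserving weak solution on $[0,T]$, and it is $L^2$-continuous by \eqref{eq:expand}. Two such solutions $u,v$ coincide: their average also comes from an element of $\Sub$, so
$$e_0=\En\big(\tfrac12(u+v)\big)=e_0-\tfrac14\|u-v\|_2^2 .$$
The set $\Sub$ is not empty, and any solution as in (i) extends to an element of $\Sub$ by restarting at time $T$. Hence (i) holds.

Otherwise $f>0$ on $(0,1]$. Apply Proposition \ref{prop:local} repeatedly, with $\delta_1=1$ and $\delta_{j+1}=\frac12\|v_j-\bar u\|_{4/3}$. The solutions $v_j$ are pairwise distinct at each $t\in(0,T)$, and their restrictions to $[0,T/2]$ satisfy (ii).
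\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Call a weak solution on $[0,T]$, $0\le T<\infty$, \emph{good} if it starts from $u_0$, satisfies (i) and (ii) on $[0,T]$, and has $\m(u(T))\le m_0$. Call a weak solution on $[0,\infty)$ good if it starts from $u_0$ and satisfies (i) and (ii). Order the good solutions by extension. The trivial solution with $T=0$ is good.

Every chain has an upper bound. This is clear unless the final times increase to a finite limit $T_*$ which is not attained. In that case the union $u$ of the chain has a weak limit $u(T_*)$ at time $T_*$, by Lemma \ref{lem:apriori}. Lower semicontinuity along the final times shows that $\m(u(T_*))\le m_0$ and that (i) persists. So the extended solution is good.

By Zorn's lemma there is a maximal good solution $u$. Suppose that its final time $T$ is finite, and consider the function $f$ associated with the datum $u(T)$. If $f$ vanishes at some positive time, the first part of the proof of Theorem \ref{thm:C} gives a good extension of $u$. Otherwise Proposition \ref{prop:local} gives one, because its final value is a value of $\bar u$, which has energy at most $\En(u(T))$ and vorticity mass at most $\m(u(T))$. Either case contradicts maximality, so $u$ is global.

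Finally, (i) and \eqref{eq:expand} give $\|u(t)-u(s)\|_2^2\le-2\langle u(s),u(t)-u(s)\rangle$ for $t\geq s$. The right-hand side tends to zero as $t\downarrow s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Choose $b$ as in setting (II) with $\int\curl b=\omega_0(\R^2)$. Since $\omega_0\in H^{-1}$, we have $u_0\in L^2_{\rm loc}$. Since the circulations agree, $u_0-b=O(|x|^{-2})$ at infinity. So $u_0-b\in L^2\cap L^{4/3}$, and Theorem \ref{thm:A} applies.
\end{proof}

\section{Theorem \ref{thm:D}: failure of concentration-cancellation}\label{sec:closure}

\begin{proof}[Proof of Theorem \ref{thm:D}]
If (i) holds, then $Q(u_j)$ is bounded in $L^1$. So the $u_j$ satisfy the inequality in (ii) with a common constant, and it passes to the limit.

Assume (ii). For disjoint intervals $(s_i,t_i)$ and $\varphi_i\in\V$, consider the map
$$\sum_i\one_{(s_i,t_i)}\nabla^s\varphi_i\longmapsto\sum_i\langle u(t_i)-u(s_i),\varphi_i\rangle .$$
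By (ii), it is a well-defined bounded linear functional on a subspace of $L^1((0,T),C_0(X))$. The Hahn--Banach theorem gives a bounded, weakly-$*$ measurable $U\colon[0,T]\to\M$ with $\partial_tu+\PP\div U=0$. Hence $(u,R)$ is a subsolution, where $R=(U-Q(u))^+$.

Let $(\bar u_j,\bar R_j)$ be given by Lemma \ref{lem:reg} with $\delta=1/j$. The fields $\bar u_j$ satisfy \eqref{eq:bounds}, and there is $\Lambda>0$ with $|\En(\bar u_j)|\le\Lambda$ and $\Tr\bar R_j\le\Lambda$ for all $j$ and $t$. Apply Theorem \ref{thm:iteration} with
$$G=3\Lambda-\En(\bar u_j)\in[2\Lambda,4\Lambda],\qquad\theta=\tfrac12,\qquad\delta=\tfrac1j .$$
We obtain $L^2$-continuous weak solutions $u_j$ with energy $3\Lambda$. Uniformly in time, the differences $u_j-\bar u_j$ are bounded in $L^2$, tend to zero in $L^{4/3}$, and have vorticities bounded in $\Ha$. Thus \eqref{eq:bounds} holds.

In the two special cases we can take $U=0$ and $U=-2\nabla^s\Delta^{-1}\partial_tu$, respectively. Then (ii) holds and $(u,R)$ is already regular. We may therefore take $(\bar u_j,\bar R_j)=(u,R)$, which gives \eqref{eq:Dhardy}.
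\end{proof}

In Theorem \ref{thm:D} the concentrations are present from the start. They can also be created by the flow, from a fixed datum and with no gain of energy. The subsolution in the following example is essentially that of Sz\'ekelyhidi \cite{Sz}.

\begin{ex}\label{ex:flat}
On $\T^2=\R^2/\Z^2$, let $u_0=(\operatorname{sgn}\sin2\pi x_2,0)$. This datum consists of two flat sheets of opposite sign, and $\m(u_0)=4$. For $0<t<\frac12$ set $u=(a,0)$, where
$$a(t,x_2)=\operatorname{sgn}(\sin2\pi x_2)\,\min\big\{1,\tfrac2t\operatorname{dist}(x_2,\tfrac12\Z)\big\}.$$
Let $\gamma=-\frac14(1-a^2)$ for $|x_2|\le\frac14$ and $\gamma=\frac14(1-a^2)$ for $|x_2-\frac12|\le\frac14$. Then $\partial_ta+\partial_2\gamma=0$, so $u$ and
$$R=\begin{pmatrix}|\gamma|&\gamma\\ \gamma&|\gamma|\end{pmatrix}$$
form a regular subsolution. With $G=\En(u_0)-\En(u)=\frac43t$ we have $\Tr R=\frac12G$. Theorem \ref{thm:iteration} gives weak solutions $u_j\in C([0,\frac12),L^2)$ such that
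$$u_j(0)=u_0,\qquad\|u_j(t)\|_2=\|u_0\|_2,\qquad\|\curl(u_j-u)(t)\|_{\Ha}\le C\sqrt t,\qquad\|(u_j-u)(t)\|_{4/3}\le\tfrac1j .$$
In particular $\m(u_j(t))\le4+C\sqrt t$. The limit $u$ is not a weak solution on any time interval, since $\div(u\otimes u)=0$ while $u$ depends on time.
\end{ex}

Table \ref{table} summarises the outcome.

\begin{table}[htbp]
\centering
\begin{tabular}{|l|c|l|}
\hline
The vorticities $\curl u_j(t)$ are & Must $u$ be a solution? & Reference\\
\hline
bounded measures & no & Theorem \ref{thm:D}\\
in a weakly compact subset of $L^1$ & yes & Theorem \ref{thm:delort}\\
bounded in $\Ha$ & no & Theorem \ref{thm:D}\\
\hline
\end{tabular}
\caption{Passage to the limit in \eqref{eq:euler} for weak solutions satisfying \eqref{eq:bounds}.}
\label{table}
\end{table}

\end{document}
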